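\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\Imag}{Im}

\title{Every Riemannian Surface Is Locally Zoll}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Zoll metric is one whose geodesics are all simple, closed and of the same length. We show that this property places no restriction on the local geometry of a surface: every germ of a smooth Riemannian metric in two dimensions is the germ of a Zoll metric on the sphere, with any prescribed length. We also show that every small perturbation of the round metric on a closed spherical cap extends to a Zoll metric if and only if the cap is smaller than a hemisphere. The proof realises the geodesics of the given metric as a Lagrangian annulus in the complex 2-sphere and then closes up this annulus by cutting off its generating function.

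\medskip
\noindent\emph{2020 Mathematics Subject Classification:} 53C22; 53C28; 53D12.
\end{abstract}

\section{Background and outline}

The 2-sphere carries many Zoll metrics. Zoll \cite{Zoll} found the rotationally symmetric ones, and Guillemin \cite{Gui}, completing work of Funk \cite{Funk}, proved that every odd function is the initial velocity of a conformal deformation of the round metric through Zoll metrics. LeBrun and Mason \cite{LM02,LM10} later constructed Zoll metrics from Lagrangian surfaces in a complex surface. The Zoll condition is nevertheless an infinite system of nonlinear constraints, one for each geodesic, and one may ask whether it leaves a trace on small open sets. Can we ever tell, by looking at an arbitrarily small piece of a surface, that it is not part of a Zoll sphere?

The known constructions do not answer this question. Zoll surfaces of revolution can have regions of negative curvature \cite[Chapter~4]{Besse}, but their germs all have a Killing field. Guillemin's theorem prescribes the metric only to first order in the deformation parameter. In the construction of LeBrun and Mason the Lagrangian is free, and the metric depends on it in a nonlinear and nonlocal way. We know of no earlier result which prescribes an arbitrary metric exactly on an open set. We show here that the answer to the question is no. The argument is organised as follows.

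\subsection{Introduction}
The Liouville form on the unit circle bundle of a surface extends to the unit disc bundle. Away from the zero section and the boundary, its derivative is a holomorphic symplectic form. The underlying complex surface is the twistor space of \cite{LM02}, in the version developed in \cite{BP23}. In the opposite direction, a sphere in the complex 2-sphere on which the holomorphic symplectic form is real gives a Zoll metric, provided it is symmetric and $C^1$-close to the standard one. This is due to LeBrun and Mason \cite{LM10}. We give a formula for the metric in terms of their holomorphic discs.

\subsection{First integrals}
For a metric close to constant curvature on a disc we construct two holomorphic functions on the twistor space, with estimates. The method is that of Pestov and Uhlmann \cite{PU} and Salo and Uhlmann \cite{SU}. Such pairs of functions were constructed by Bohr, Monard and Paternain \cite{BMP}, who showed that they blow down the boundary of the twistor space. This is the closest earlier work on the local side. These functions do not in general preserve the symplectic form, and so they do not produce a Lagrangian.

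\subsection{Darboux coordinates}
The main new step is a Darboux theorem which holds up to the degenerate boundary of the twistor space. We show that the image of the two functions is a wedge in $\C^2$ which contains the rays from its inner points to the origin. An integral along these rays corrects the functions to symplectic coordinates.

\subsection{Zoll extensions}
In Darboux coordinates the geodesics of the given metric form a Lagrangian annulus. Lagrangians can be glued with cut-off functions, and the uniqueness of holomorphic discs ensures that the gluing does not disturb the given metric. We obtain the following.

\begin{Theorem*}
Every point of a smooth Riemannian surface has a neighbourhood isometric to an open subset of a Zoll sphere. The length of the geodesics of this sphere may be prescribed arbitrarily.
\end{Theorem*}

The same method treats perturbations of the round metric on any cap smaller than a hemisphere, and this bound is sharp. All metrics in this paper are $C^\infty$.

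\section{Introduction}

\subsection{The twistor space of a surface}
Let $U\subset\C$ carry the metric $g=e^{2\rho}|dz|^2$. Write $\Delta$ for the open unit disc, with coordinate $\mu$, and put $Z_U=U\times\overline\Delta$. We identify the boundary $|\mu|=1$ with the unit circle bundle $SU$ by sending $(z,\mu)$ to the vector $ie^{-\rho}\mu$ at $z$. With $\mu=e^{i\vartheta}$, the geodesic vector field is
\begin{equation}\label{X}
X=e^{-\rho}\mu\,(i\partial_z-\rho_z\partial_\vartheta)-e^{-\rho}\mu^{-1}(i\partial_{\bar z}+\rho_{\bar z}\partial_\vartheta).
\end{equation}
The map $\mu\mapsto-\mu$ reverses geodesics. The words even and odd will refer to this map unless we say otherwise. The Liouville form on $SU$ is the restriction of
\[
\lambda_g=\frac{e^\rho}{2i}\Bigl(\frac{dz}{\mu}-\mu\,d\bar z\Bigr),
\]
whose derivative is
\begin{equation}\label{Omegag}
\Omega_g=\frac{e^\rho}{2i\mu^2}\,\alpha_1\wedge\alpha_2,\qquad
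\alpha_1=dz+\mu^2d\bar z,\qquad
\alpha_2=d\mu-\mu(\rho_{\bar z}+\mu^2\rho_z)\,d\bar z .
\end{equation}
The forms $\alpha_1,\alpha_2$ are smooth and linearly independent on all of $Z_U$, including the boundary. The restriction of $\Omega_g$ to $SU$ is real, and its kernel is spanned by $X$.

\begin{Definition}
A function $u$ on $Z_U$, smooth up to the boundary, is \emph{holomorphic} if $du$ lies in the span of $\alpha_1$ and $\alpha_2$ at every point.
\end{Definition}

\begin{Lemma}\label{holo}
A smooth function $u$ on $Z_U$ is holomorphic if and only if $\partial_{\bar\mu}u=0$ and $Xu=0$ on $SU$.
\end{Lemma}
\begin{proof}
The common kernel of $\alpha_1$ and $\alpha_2$ is spanned by $\partial_{\bar\mu}$ and
$\Xi=\partial_{\bar z}-\mu^2\partial_z+\mu(\rho_{\bar z}+\mu^2\rho_z)\partial_\mu$.
Suppose $\partial_{\bar\mu}u=0$. Then $\Xi u$ is holomorphic in $\mu$, so it vanishes if and only if its boundary values vanish. On the boundary, \eqref{X} gives $Xu=-ie^{-\rho}\mu^{-1}\Xi u$.
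\end{proof}

\subsection{The complex 2-sphere}
Let $\X=\CP^1\times\CP^1$ have affine coordinates $(z_+,z_-)$. Let $Q$ be the diagonal and $\sigma$ the involution which exchanges the factors. The complex 2-sphere $\X\setminus Q$ carries the holomorphic symplectic form
\[
\Omega=\frac{i\,dz_+\wedge dz_-}{(z_+-z_-)^2}=\frac{dw\wedge dm}{2i\,m^2},\qquad\text{where } z_\pm=w\pm m .
\]
We have $\sigma(w,m)=(w,-m)$ and $\sigma^*\Omega=-\Omega$. Where $m\neq0$ we shall use real coordinates $(x,y,\ell,\theta)$ defined by
\[
w/m=x+iy,\qquad m=e^{\ell+i\theta}.
\]
Since $2i\,\Omega=d(w/m)\wedge d\log m$, we have
\begin{equation}\label{ImOmega}
\Imag\Omega=\tfrac12\,d(\ell\,dx+y\,d\theta).
\end{equation}

\begin{Definition}
A smooth surface in $\X\setminus Q$ is \emph{real} if it is $\sigma$-invariant and the restriction of $\Imag\Omega$ to it vanishes.
\end{Definition}

\begin{Example}[constant curvature]\label{model}
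For $\kappa\in\{0,1\}$ let $\rho_\kappa=-\log(1+\kappa|z|^2)$. The metric $g_0$ is flat, and $g_1$ is the round metric with geodesics of length $\pi$. On the region $\kappa|z|^2<1$, define $\beta_\kappa=(w,m)$ by
\[
w=\frac{z+\mu^2\bar z}{1-\kappa\mu^2\bar z^2},\qquad m=\frac{\mu(1+\kappa|z|^2)}{1-\kappa\mu^2\bar z^2}.
\]
For $\kappa=1$ this says that $z_\pm=(z\pm\mu)/(1\mp\mu\bar z)$; on the boundary these are the two poles of the geodesic. The map $\beta_\kappa$ is holomorphic and $\beta_\kappa^*\Omega=\Omega_{g_\kappa}$. It suffices to check this at $z=0$, since both sides are invariant under the orientation-preserving isometries. The boundary is mapped into the real surface
\[
N_\kappa=\{y=0,\ \ell=\ell_\kappa(x)\},\qquad \ell_\kappa(x)=-\tfrac12\log(1-\kappa x^2).
\]
Write $D_s=\{|z|\le s\}$. The map $\beta_\kappa$ identifies the space of oriented geodesics which meet $D_s$ with the band $|x|\le j(s)$ in $N_\kappa$, where $j(s)=2s/(1+\kappa s^2)$. The closure $\overline N_1$ of $N_1$ in $\X$ is obtained by adding two points. It is the graph of the antipodal map.
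\end{Example}

We need the following result of LeBrun and Mason. They state it in the quotient $\X/\sigma=\CP^2$ for a class of surfaces which they call docile, and which contains a $C^1$-neighbourhood of $\overline N_1/\sigma$.

\begin{Theorem}[\cite{LM10}]\label{LM}
Let $N\subset\X\setminus Q$ be a smooth $\sigma$-invariant sphere which is sufficiently $C^1$-close to $\overline N_1$. For every $z\in\CP^1$ there is a holomorphic disc $u_z\colon\overline\Delta\to\X$ with boundary on $N$, such that $u_z(-\mu)=\sigma u_z(\mu)$ and $u_z$ meets $Q$ only at $u_z(0)=(z,z)$, transversally. This disc is unique up to rotation of $\mu$. It is a smooth embedding, and it depends smoothly on $z$.
\end{Theorem}

Existence and uniqueness are \cite[Theorem~1 and Lemma~2]{LM10}. Embeddedness and the passage between $\CP^2$ and $\X$ are in \cite[Proposition~1]{LM10} and its proof. Smooth dependence comes from the Fredholm regularity of the discs, which is part of the proof of their Theorem~1.

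For $z\in\C$ we fix the rotation by requiring that $\partial_\mu(m\circ u_z)(0)$ be positive, and we define $\rho_N$ by
\begin{equation}\label{rhoN}
e^{-\rho_N(z)}=\partial_\mu(m\circ u_z)(0).
\end{equation}
Under a M\"obius change of $z$, the first-order part of $m$ along $Q$ transforms as a tangent vector. Hence $g_N=e^{2\rho_N}|dz|^2$ is a smooth metric on all of $\CP^1$, and the discs form a smooth map $u$ from its unit disc bundle to $\X$. That real spheres give Zoll metrics is known from \cite{LM02,LM10}; see also \cite{BP26}. We include a proof because we need the formula \eqref{rhoN}.

\begin{Proposition}\label{recon}
If the sphere $N$ in Theorem~\ref{LM} is real, then $g_N$ is a Zoll metric with geodesics of length $\pi$.
\end{Proposition}
\begin{proof}
Write $g=g_N$ and $\rho=\rho_N$. For a tangent vector $\zeta\in\C$ at $z$, consider
\[
G(\mu)=\Omega(\partial_\zeta u_z,\ i\mu\,\partial_\mu u_z).
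\]
This function is odd, holomorphic for $0<|\mu|<1$, and real for $|\mu|=1$. Along the disc we have $w=z+O(\mu^2)$ and $m=e^{-\rho}\mu+O(\mu^3)$, so the principal part of $G$ at $0$ is $e^\rho\zeta/2\mu$. It follows that
\[
G(\mu)=\tfrac12e^\rho(\zeta/\mu+\mu\bar\zeta).
\]
By \eqref{Omegag} this equals $\Omega_g(\zeta,\partial_\vartheta)$ on the boundary. On the circle bundle, the closed form $u^*\Omega-\Omega_g$ therefore has zero contraction with $\partial_\vartheta$, and so is invariant under rotation of $\mu$. It is also odd. Hence it vanishes.

Consequently $u\colon S\CP^1\to N$ is a submersion whose kernel is spanned by $X$. Since $N$ is simply connected, $u$ is a fibre bundle with connected fibres, and these are the orbits of the geodesic flow. Thus all geodesics are closed. By Stokes' theorem they have a common length $L$. They are simple because the boundary of each $u_z$ is embedded.

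Finally, $\lambda_g/L$ is a connection form on a circle bundle over $N$ with total space $\mathbb{R}P^3$. The Euler number is $\pm2$, so $2L=|\int_N\Omega|$. This integral is the same for $N$ as for $\overline N_1$, where $L=\pi$.
\end{proof}

\section{First integrals}

In this section and the next we fix $\kappa\in\{0,1\}$ and a radius $R$ with $\kappa R^2<1$. We consider a metric $g=e^{2\rho}|dz|^2$ on $D_R$ for which
\[
\delta=\|\rho-\rho_\kappa\|_{C^K(D_R)}
\]
is small. The discs $D_s$ with $s\le R$ are then strictly convex and free of conjugate points. We write $Z_s$ for $Z_{D_s}$.

Only a bounded number of derivatives will ever need to be small. We write $O(\delta)$ for a quantity whose $C^k$-norm is at most a constant times $\delta$, where $k$ can be made as large as we need by taking $K$ large. The constants depend on the radii chosen, but not on $\rho$. All the objects we construct are $C^\infty$.

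\subsection{Prescribing the mean value}
For a function $v$ on the circle bundle we write $v=\sum v_k(z)\mu^k$.

\begin{Lemma}\label{mean}
Let $r<R$. Let $v^\kappa$ be a smooth even first integral of $g_\kappa$ on $SD_R$, and let $a=v_0^\kappa+O(\delta)$ be a smooth function on $D_R$. Then $g$ has a smooth even first integral $v$ on $SD_r$ with $v_0=a$ and $v=v^\kappa+O(\delta)$.
\end{Lemma}
\begin{proof}
Choose $r<r'<R$. Every geodesic which meets $D_{r'}$ leaves $D_R$ transversally. Evaluate $v^\kappa$ at the exit vector of the $g$-geodesic, and take the even part. This gives a smooth even first integral $\tilde v=v^\kappa+O(\delta)$ of $g$ on $SD_{r'}$. It remains to correct the error $e=a-\tilde v_0=O(\delta)$.

For a smooth function $q$ supported in $D_{r'}$, let $I_gq$ be its integral along the $g$-geodesics of $D_R$. This is a smooth even first integral. The operator $\mathcal N_gq=(I_gq)_0$ is an elliptic pseudodifferential operator of order $-1$ \cite{PU}.

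Embed $(D_R,g_\kappa)$ in a flat torus or in the round sphere, and let $\Lambda=(1-\nabla^2)^{-1/2}$ on this closed surface. Choose real cut-off functions $\chi,\chi'$ with $\chi^2+\chi'^2>0$, where $\chi$ is supported in the interior of $D_{r'}$, and $\chi=1$ and $\chi'=0$ near $D_r$. Put
\[
P_g=\chi\mathcal N_g\chi+\chi'\Lambda\chi' .
\]
The operator $P_{g_\kappa}$ is elliptic, self-adjoint and non-negative. If $P_{g_\kappa}q=0$, then $\chi'q=0$ and $I_{g_\kappa}(\chi q)=0$. The Radon transform is injective on functions with compact support in the plane or in an open hemisphere, so $q=0$. Hence $P_{g_\kappa}\colon H^s\to H^{s+1}$ is invertible for every $s$.

Changing from geodesic to Euclidean polar coordinates gives
\[
\chi\mathcal N_g\chi\,q(z)=\int_0^{2\pi}\!\!\int_0^\infty A_g(z,t,\phi)\,q(z+te^{i\phi})\,dt\,d\phi,
\]
with $A_g$ smooth and $A_g=A_{g_\kappa}+O(\delta)$. The norm $H^s\to H^{s+1}$ of such an operator is bounded by finitely many derivatives of its amplitude. For fixed $s$ and small $\delta$, the operator $P_g$ is therefore invertible with a uniform bound. The function $q=P_g^{-1}(\chi e)$ is $O(\delta)$, and it is smooth by elliptic regularity. On $D_r$ we have $\mathcal N_g(\chi q)=e$, so $v=\tilde v+I_g(\chi q)$ is as required.
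\end{proof}

\subsection{Holomorphic coordinates}

\begin{Definition}
A map $\beta=(W,M)\colon Z_r\to\C^2$ is \emph{adapted} if it is holomorphic, $\beta=\beta_\kappa+O(\delta)$, the functions $W$ and $M/\mu$ are smooth and even, $M/\mu$ has no zeros, and
\[
W(z,0)=z,\qquad \partial_\mu M(z,0)=e^{-\rho(z)}.
\]
\end{Definition}

\begin{Proposition}\label{adapted}
For every $r<R$ and all sufficiently small $\delta$ there is an adapted map on $Z_r$.
\end{Proposition}
\begin{proof}
The two terms of \eqref{X} raise and lower the power of $\mu$ by one. So for any even first integral $v$,
\[
X\Bigl(\sum_{k\ge0}v_k\mu^k\Bigr)=-ie^{-\rho}\mu^{-1}\partial_{\bar z}v_0,\qquad
X\Bigl(\sum_{k\ge2}v_k\mu^k\Bigr)=-ie^{-\rho}\mu\,\partial_zv_0 .
\]
Apply Lemma~\ref{mean} with $v^\kappa=w\circ\beta_\kappa$ and $a=z$, and let $W=\sum_{k\ge0}v_k\mu^k$. Then $XW=0$.

Apply it again with $v^\kappa=\log|m\circ\beta_\kappa|^2$, whose mean value is $-2\rho_\kappa$, and with $a=-2\rho$. Let
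\[
M=\mu\exp\Bigl(-\rho+\sum_{k\ge2}v_k\mu^k\Bigr).
\]
Since $X(i\vartheta-\rho)=-2ie^{-\rho}\mu\rho_z$, we have $XM=0$.

Both functions extend holomorphically in $\mu$, and so are holomorphic by Lemma~\ref{holo}. With $\rho_\kappa$ and $v^\kappa$ in place of $\rho$ and $v$, the same formulas return $\beta_\kappa$. This gives the estimate.
\end{proof}

Near $N_\kappa$ we replace $\ell$ by $n=\ell_\kappa(x)-\ell$, so that $N_\kappa=\{n=y=0\}$.

\begin{Lemma}\label{graph}
Let $\beta$ be adapted on $Z_{r''}$, let $r<r'<r''$, and let $\delta$ be small. Then $\beta(SD_{r''})$ contains a $\sigma$-invariant graph
\[
n=n_\beta(x,\theta),\qquad y=y_\beta(x,\theta),\qquad |x|\le j(r'),
\]
with $n_\beta,y_\beta=O(\delta)$, and this graph contains $\beta(SD_r)$. If $\beta^*\Omega=\Omega_g$, then the graph is real.
\end{Lemma}
\begin{proof}
Choose $r'<r_*<r''$. Let $\mathcal A$ be the annulus of outward unit vectors at $\partial D_{r''}$ whose $g_\kappa$-geodesic meets $D_{r_*}$. The map $\beta_\kappa$ embeds $\mathcal A$ onto the band $|x|\le j(r_*)$ of $N_\kappa$. Hence $\beta$ embeds $\mathcal A$ as a graph which is $O(\delta)$-close to that band, and we take the part of it over $|x|\le j(r')$.

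The map $\beta$ is constant along $g$-geodesics. Every $g$-geodesic on which $|x\circ\beta|\le j(r')$ leaves $D_{r''}$ through $\mathcal A$. So the graph is exactly the image of these geodesics. This set of geodesics is invariant under reversal, and it contains every geodesic which meets $D_r$. The last statement holds because $\Omega_g$ is real on $SD_{r''}$.
\end{proof}

\section{Darboux coordinates}

\subsection{The wedge}
For $s\le R$ let $\W_s=\beta_\kappa(D_s\times\Delta)$. This is a wedge in $\C^2$ whose edge lies in $N_\kappa$. Put $\Pi=\kappa w^2-m^2$. A direct calculation along $\beta_\kappa$ gives
\begin{equation}\label{inverse}
\Pi=\frac{\kappa z^2-\mu^2}{1-\kappa\mu^2\bar z^2},\qquad
\frac{z}{1-\kappa|z|^2}=\frac{w+\Pi\bar w}{1-|\Pi|^2}\quad(|\mu|<1).
\end{equation}
In fact $\beta_\kappa$ is a diffeomorphism from $\{\kappa|z|^2<1\}\times\Delta$ onto $\{|\Pi|<1\}$. For $\kappa=0$ this is immediate from \eqref{inverse}. For $\kappa=1$ the inverse takes $z$ to be the midpoint of the shorter arc from $z_-$ to $z_+$, which lies in $|z|<1$ precisely when $|\Pi|=|z_+z_-|<1$.

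\begin{Lemma}\label{star}
If $q\in\W_s$ and $0\le t\le1$, then $tq\in\W_s$.
\end{Lemma}
\begin{proof}
At $q$, write $\Pi=pe^{2i\phi}$ with $0\le p<1$, and $w=e^{i\phi}(w_1+iw_2)$. At $tq$, the squared modulus of the right-hand side of the second equation in \eqref{inverse} is
\[
\frac{t^2w_1^2}{(1-t^2p)^2}+\frac{t^2w_2^2}{(1+t^2p)^2}.
\]
Both terms are non-decreasing in $t\in[0,1]$.
\end{proof}

To control perturbations near the edge we blow it up. Where $n>0$, use the coordinates $(x,\theta,n,S)$ with $S=y/n$. Let $\mathcal B$ be the manifold with boundary obtained by adding to $\C^2\setminus N_\kappa$ the points $n=0$ of this chart.

We claim that $\beta_\kappa$ lifts to a smooth embedding $\hat\beta_\kappa\colon Z_R\to\mathcal B$ which takes $SD_R$ into $\partial\mathcal B$. Write $\mu=e^{-\tau+i\vartheta}$ and $z=e^{i\vartheta}(a+ib)$. The functions $n$ and $y$ vanish at $\tau=0$, and there
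\[
\partial_\tau n=\frac{1-\kappa^2|z|^4}{|1-\kappa\mu^2\bar z^2|^2}>0,\qquad
x=\frac{2a}{1+\kappa|z|^2},\qquad
S=(1-\kappa x^2)\,\frac{2b}{1-\kappa|z|^2}.
\]
The map $(a,b)\mapsto(x,S)$ is an embedding of $\{\kappa|z|^2<1\}$. For $\kappa=1$ one sees this by writing $(x_1,x_2,x_3)$ for the stereographic image of $a+ib$, so that $x=x_1$ and $S=(1-x_1^2)x_2/x_3$ with $x_3>0$. Moreover $\theta-\vartheta$ is a function of $(a,b)$. This proves the claim.

\begin{Proposition}\label{rays}
Let $\beta$ be adapted on $Z_{r_4}$, and let $r<r_3<r_4$. For small $\delta$, the map $\beta$ is a diffeomorphism from $\operatorname{int}D_{r_3}\times\Delta$ onto an open set $\mathcal U\subset\C^2$, and
\[
tq\in\mathcal U\qquad\text{for all } q\in\beta(D_r\times\Delta) \text{ and } 0\le t\le1 .
\]
\end{Proposition}
\begin{proof}
Choose $r<r_1<r_2<r_3$. By Lemma~\ref{graph}, $\beta(SD_{r_3})$ lies in a graph over $N_\kappa$. Subtracting $n_\beta$ and $y_\beta$ from the coordinates $n$ and $y$, with a cut-off, gives a diffeomorphism $\Psi=\mathrm{id}+O(\delta)$ of $\C^2$ which maps $\beta(SD_{r_3})$ into $N_\kappa$.

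The functions $n\circ\Psi\circ\beta$ and $y\circ\Psi\circ\beta$ vanish at $\tau=0$. Their quotients by $\tau$ are therefore smooth, and differ by $O(\delta)$ from the corresponding quotients for $\beta_\kappa$. Hence $\Psi\circ\beta$ lifts to a map $Z_{r_3}\to\mathcal B$ which equals $\hat\beta_\kappa+O(\delta)$ and takes $SD_{r_3}$ into $\partial\mathcal B$. For small $\delta$ this lift is again an embedding, and
\[
\Psi\beta(D_r\times\Delta)\subset\W_{r_1},\qquad \W_{r_2}\subset\Psi(\mathcal U).
\]
It remains to show that $\Psi(tq)\in\W_{r_2}$.

Put $q'=\Psi(q)$. For $s\ge0$ we compare the two curves
\[
c(s)=\Psi(e^{-s}q),\qquad c_0(s)=e^{-s}q'.
\]
By Lemma~\ref{star}, $c_0$ stays in $\W_{r_1}$. Since $c(0)=c_0(0)$ and $\Psi=\mathrm{id}+O(\delta)$, we have
\[
|c(s)-c_0(s)|\le C\delta\min(s,1).
\]
Outside a fixed neighbourhood of $N_\kappa$, it follows at once that the two points are $O(\delta)$-close in $\mathcal B$.

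Suppose instead that $c_0(s)$ is near $N_\kappa$. Then $|\Pi(c_0(s))|=e^{-2s}|\Pi(q')|$ is near $1$, so $s$ is small and $q'$ is also near $N_\kappa$. Scaling by $e^{-s}$ fixes $x$, $y$ and $\theta$ and adds $s$ to $n$. Thus $n(c_0(s))\ge s$, and
\[
n(c)=n(c_0)\,(1+O(\delta)),\qquad y(c)=y(c_0)+O(\delta)\,n(c_0).
\]
As $S$ is bounded on this part of $\W_{r_1}$, we obtain $n(c)>0$ and $S(c)=S(c_0)+O(\delta)$. So here too the points are $O(\delta)$-close in $\mathcal B$.

The compact set $\hat\beta_\kappa(Z_{r_1})$ lies in the interior of $\hat\beta_\kappa(Z_{r_2})$ relative to $\mathcal B$. Therefore $c(s)\in\W_{r_2}$ for small $\delta$. The case $t=0$ holds because $\beta(0,0)=0$.
\end{proof}

\subsection{Normalising the symplectic form}

\begin{Theorem}\label{darboux}
For every $r<R$ and all sufficiently small $\delta$, there is an adapted map $b\colon Z_r\to\C^2$ with $b^*\Omega=\Omega_g$.
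\end{Theorem}
\begin{proof}
Choose $r<r_3<r_4<R$ and an adapted map $\beta=(W,M)$ on $Z_{r_4}$. Write $dW\wedge dM=A\,\alpha_1\wedge\alpha_2$. The function $A$ is smooth and $O(\delta)$-close to the corresponding function for $\beta_\kappa$, so it has no zeros. By \eqref{Omegag},
\[
\Omega_g=f\,\beta^*\Omega,\qquad f=\frac{e^\rho}{A}\Bigl(\frac M\mu\Bigr)^2=1+O(\delta).
\]
The function $f$ is smooth and even. At $\mu=0$ we have $A=e^{-\rho}$, and so $f=1$ there. Both 2-forms are closed, so $df\wedge dW\wedge dM=0$. Hence $f$ is holomorphic.

Since $A$ has no zeros, $dW$ and $dM$ span the same bundle as $\alpha_1$ and $\alpha_2$, up to and including the boundary. Every holomorphic function $u$ on $Z_{r_3}$ thus satisfies $du=u_W\,dW+u_M\,dM$ with smooth coefficients, whose $C^k$-norms are controlled by the $C^{k+1}$-norm of $u$. In the interior these coefficients are the ordinary complex derivatives of $u\circ\beta^{-1}$, so they are again holomorphic. By iteration, $F=f\circ\beta^{-1}$ is a holomorphic function on $\mathcal U$ whose derivatives of every order are bounded, and $F=1+O(\delta)$.

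By Proposition~\ref{rays} we may define
\[
\varphi(q)=\int_0^1\bigl(F(tq)-1\bigr)\frac{dt}{t},\qquad q\in\beta(D_r\times\Delta).
\]
The integral converges because $F(0)=1$. The function $\varphi$ is holomorphic, is even in $M$, and vanishes where $M=0$. For a multi-index $\gamma\neq0$,
\[
\partial^\gamma\varphi(q)=\int_0^1t^{|\gamma|-1}\,\partial^\gamma F(tq)\,dt .
\]
So all derivatives of $\varphi\circ\beta$ are bounded on $D_r\times\Delta$. It therefore extends to a smooth holomorphic function on $Z_r$, and this function is $O(\delta)$. Finally,
\[
(W\partial_W+M\partial_M)\varphi=F-1 .
\]

Now put $b=(w,m)=e^{\varphi\circ\beta}(W,M)$. This map is adapted, and $w/m=W/M$. The operator $W\partial_W+M\partial_M$ is differentiation in $\log M$ with $W/M$ held fixed. Hence
\[
2i\,b^*\Omega=d(W/M)\wedge(d\log M+d\varphi)=f\,d(W/M)\wedge d\log M=2i\,\Omega_g. \qedhere
\]
\end{proof}

\section{Zoll extensions}

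\subsection{Generating functions}
For a real-valued function $h(x,\theta)$ we write
\[
\Gamma(h)=\{\ell=\partial_xh,\ y=\partial_\theta h\}.
\]
We call $h$ \emph{antisymmetric} if $h(-x,\theta+\pi)=-h(x,\theta)$. By \eqref{ImOmega}, the surface $\Gamma(h)$ is then real. For example, $N_\kappa=\Gamma(h_\kappa)$ with $h_\kappa(x)=\int_0^x\ell_\kappa$.

\begin{Lemma}\label{gen}
Let $r<r'<R$ and let $\delta$ be small. There are an adapted map $b$ on $Z_r$ and a smooth antisymmetric function $h=h_\kappa+O(\delta)$ on $|x|\le j(r')$ such that $b(SD_r)\subset\Gamma(h)$.
\end{Lemma}
\begin{proof}
Apply Theorem~\ref{darboux} with a radius between $r'$ and $R$, and then Lemma~\ref{graph}. On the resulting real graph the form $\ell\,dx+y\,d\theta$ is closed, by \eqref{ImOmega}. The involution $\sigma$ changes the sign of this form, and it acts on the circle $x=0$ by a rotation. So the period of the form around that circle is zero, and the form is exact. Take $h$ to be its antisymmetric primitive.
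\end{proof}

The next statement is what allows us to alter the surface freely away from the geodesics we care about.

\begin{Proposition}\label{glue}
Let $N$ be a real sphere as in Theorem~\ref{LM}, and let $g=e^{2\rho}|dz|^2$ be a metric on $U\subset\C$. Suppose that $b=(w,m)\colon Z_U\to\C^2$ is holomorphic in $\mu$ and maps $SU$ into $N$. Suppose also that $w$ and $m/\mu$ are even, that $m/\mu$ has no zeros, and that $w(z,0)=z$ and $\partial_\mu m(z,0)=e^{-\rho(z)}$. Then the Zoll metric $g_N$ equals $g$ on $U$.
\end{Proposition}
\begin{proof}
For $z\in U$ the disc $b(z,\cdot)$ has all the properties listed in Theorem~\ref{LM}, and $\partial_\mu m(z,0)>0$. By uniqueness it is $u_z$. Now \eqref{rhoN} gives $\rho_N(z)=\rho(z)$, and $g_N$ is Zoll by Proposition~\ref{recon}.
\end{proof}

\subsection{Germs}

\begin{Theorem}\label{germ}
Let $g$ be a smooth Riemannian metric on a surface, let $p$ be a point of the surface, and let $L>0$. Then some neighbourhood of $p$ embeds isometrically in a smooth Zoll sphere whose geodesics have length $L$.
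\end{Theorem}
\begin{proof}
By rescaling we may suppose $L=\pi$. Choose an isothermal coordinate centred at $p$. After a holomorphic change of the form $z\mapsto c_1z+c_2z^2$, we have $g=e^{2\rho}|dz|^2$ with $\rho(0)=0$ and $d\rho(0)=0$.

The function $\rho(\varepsilon z)$ is $O(\varepsilon^2)$ in every $C^K(D_3)$. Apply Lemma~\ref{gen} to it with $\kappa=0$, $r=1$, $r'=2$ and $R=3$. We obtain an adapted map $(w_\varepsilon,m_\varepsilon)$ on $Z_1$ and an antisymmetric function $k_\varepsilon=O(\varepsilon^2)$ on $|x|\le4$. The image of $SD_1$ lies in the part of $\Gamma(k_\varepsilon)$ where $|x|\le3$. On $Z_\varepsilon$ define
\[
b(z,\mu)=\bigl(\varepsilon\,w_\varepsilon(z/\varepsilon,\mu),\ m_\varepsilon(z/\varepsilon,\mu)\bigr).
\]
This rescaling multiplies $x$ and $y$ by $\varepsilon$ and leaves $\ell$ and $\theta$ unchanged. Hence $b(SD_\varepsilon)$ lies in the part of $\Gamma\bigl(\varepsilon k_\varepsilon(x/\varepsilon,\theta)\bigr)$ where $|x|\le3\varepsilon$.

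Let $\chi$ be an even cut-off function which equals $1$ near $[-3,3]$ and is supported in $(-4,4)$. Put
\[
H(x,\theta)=h_1(x)+\chi(x/\varepsilon)\bigl(\varepsilon k_\varepsilon(x/\varepsilon,\theta)-h_1(x)\bigr).
\]
Since $h_1$ vanishes to third order at $0$, the function $\varepsilon^{-1}h_1(\varepsilon x)$ is $O(\varepsilon^2)$ in $C^2([-4,4])$. So $H-h_1$ has the form $\varepsilon E(x/\varepsilon,\theta)$ with $\|E\|_{C^2}=O(\varepsilon^2)$. It follows that
\[
\|H-h_1\|_{C^2}=O(\varepsilon).
\]

The function $H$ is smooth and antisymmetric, and it equals $h_1$ for $|x|\ge4\varepsilon$. The closure $N$ of $\Gamma(H)$ is therefore a smooth real sphere which tends to $\overline N_1$ in $C^1$ as $\varepsilon\to0$. It contains $b(SD_\varepsilon)$. For small $\varepsilon$, Proposition~\ref{glue} shows that $g_N=g$ on $D_\varepsilon$.
\end{proof}

\begin{Remark}
The spheres $N$ need not converge in $C^2$, and the curvature of $g_N$ at $p$ is that of $g$, whatever $\varepsilon$ may be. It is therefore essential that Theorem~\ref{LM} asks only for $C^1$-closeness. Theorem~\ref{germ} has no real-analytic analogue, since an analytic metric on the sphere cannot be flat on an open set.
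\end{Remark}

\begin{Example}[curvature]
For any smooth function $k$ near $0\in\C$, the equation $4\rho_{z\bar z}=-ke^{2\rho}$ has a solution on a small disc. Hence every germ of a smooth function is the germ of the Gauss curvature of a Zoll metric. More generally, any local differential equation or inequality which is satisfied by all Zoll metrics of a given length is satisfied by all metrics.
\end{Example}

\begin{Example}[local pathologies]
A generic metric has no non-trivial first integral which is polynomial in the momenta, even locally \cite{KM}. By Theorem~\ref{germ} the same happens on an open subset of a suitable Zoll sphere, although its geodesic flow is periodic. Similarly, the metric announced in \cite{OAI}, which has no smooth isometric immersion in $\mathbb R^3$ near a certain point, gives a Zoll sphere with the same defect.
\end{Example}

\subsection{Caps}

\begin{Theorem}\label{cap}
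Let $C$ be a closed geodesic disc of radius $\varrho\in(0,\pi)$ in the unit sphere. If $\varrho<\pi/2$, then every metric on $C$ which is sufficiently $C^\infty$-close to the round metric embeds isometrically in a Zoll sphere with geodesics of length $2\pi$. If $\varrho\ge\pi/2$, then there are metrics on $C$, arbitrarily close to the round one, which embed isometrically in no Zoll sphere.
\end{Theorem}
\begin{proof}
Let $\varrho<\pi/2$, and rescale so that the round metric is $g_1$. Extend the given metric to a metric on the sphere which is close to $g_1$. Solutions of the Beltrami equation depend continuously on the coefficient in $C^\infty$ \cite{ES}, so a diffeomorphism close to the identity makes this metric conformal to $g_1$. We may thus assume that $g=e^{2\rho}|dz|^2$ with $\rho$ close to $\rho_1$, and that $C\subset D_r$ for a fixed $r<1$.

Choose $r<r_*<r'<R<1$ and apply Lemma~\ref{gen} with $\kappa=1$. For small $\delta$, the set $b(SD_r)$ lies over $|x|\le j(r_*)$. Let $\chi(x)$ be an even cut-off function which equals $1$ near this interval and is supported in $|x|<j(r')$. The closure of $\Gamma\bigl(h_1+\chi(h-h_1)\bigr)$ is a real sphere which is $O(\delta)$-close to $\overline N_1$ and contains $b(SD_r)$. Proposition~\ref{glue} gives the extension.

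Now let $\varrho\ge\pi/2$. Consider a metric $ds^2+f(s)^2d\phi^2$, where $f=\sin s$ outside a fixed neighbourhood of $\pi/2$ and $f=(1+\varepsilon)\sin(s+\varepsilon)$ on a smaller one. These metrics can be chosen to tend to the round one as $\varepsilon\downarrow0$. The circle $s=\pi/2-\varepsilon$ is a simple closed geodesic in the interior of $C$. Its length is $2\pi(1+\varepsilon)$, and the curvature along it is $1$. Its non-zero normal Jacobi fields are therefore not periodic over this length, which is impossible in a Zoll sphere.
\end{proof}

\section{Concluding comments and further questions}

Theorem~\ref{cap} is perturbative, and we have not determined which discs embed in a Zoll sphere in general. The natural conjecture is that every strictly convex disc without conjugate points does. Our argument would need two changes to reach this. The wedge would no longer be close to a star-shaped model, and the Lagrangian annulus might not lie in any sphere to which the results of \cite{LM10} apply.

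The proof also relies on dimension two, where Zoll metrics near the round one are parametrised by an unconstrained function. We do not know whether the Zoll property restricts the local geometry in dimension three or more.

Finally, Zoll magnetic systems arise from Lagrangian surfaces in ruled surfaces over bases of any genus \cite{BP26}. A magnetic version of Theorem~\ref{darboux} would be the first step towards showing that these systems, too, are locally arbitrary.

\end{document}
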